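# Logarithmic Competitiveness in Distributed Queueing Requires Randomization and an Oblivious Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Distributed queueing is the problem of ordering the requests for a shared object that moves through a network. Ghodselahi and Kuhn showed that the Arrow protocol on a random tree embedding is $O(\log n)$-competitive on every $n$-node network against an oblivious adversary. All known deterministic protocols have larger ratios, while the best published lower bound, from 1992, is $\Omega(\log n/\log\log n)$.

We show that the logarithmic ratio cannot be derandomized. There are networks on which the communication cost of every deterministic protocol has competitive ratio at least $(\log n)^{7/6-o(1)}$. Against an adaptive adversary, every randomized protocol has ratio at least $(\log n)^{11/10-o(1)}$. Both bounds hold for sequential requests and for unbounded messages and memory. They carry over to distributed directories and mobile user tracking. The proof turns a protocol with a smaller ratio into a map of a high-dimensional ball that is close to the identity but shrinks volume everywhere.

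## 1 Introduction

A node that needs a mobile shared object first has to find it. Announcing every move widely makes moves expensive, and announcing too little makes searches expensive. Directories for distributed shared memory and transactional memory, token-based mutual exclusion, and location services for mobile users all have to balance these costs [3, 8, 13, 20, 21]. Their quality is measured against an algorithm that always knows where the object is.

**Distributed Queueing:** The common core of these tasks is to arrange requests in a queue. Each new request has to be reported to the node that issued the preceding one. The offline cost of doing so is the distance between the two nodes. An online protocol also pays for searching and for keeping its location information up to date.

**The Role of Randomization:** The Arrow protocol [8, 20] solves the problem by reversing pointers on a fixed tree. Ghodselahi and Kuhn [10] proved that on the random tree of Fakcharoenphol, Rao, and Talwar [9], it is $O(\log n)$-competitive even for concurrent requests and asynchronous communication. They point out one advantage that the older hierarchical protocols retain. Those protocols are deterministic and tolerate an adaptive adversary, whereas the $O(\log n)$ bound needs the requests to be independent of the tree. This leaves the question of whether some protocol has both advantages.

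**Contribution:** We answer the question in the negative. Throughout, the cost of a protocol is the number of messages that it sends.

**Theorem 1.1.** *For every $\eta>0$ and all sufficiently large $n$, there is an unweighted $n$-node network on which every deterministic queueing protocol has competitive ratio at least $(\log n)^{7/6-\eta}$.*

To our knowledge, this is the first superlogarithmic lower bound for the problem, and the first separation of its deterministic and randomized competitive ratios on general networks. Coin tosses do not restore the logarithmic ratio if the adversary sees their outcomes afterwards.

**Theorem 1.2.** *For every $\eta>0$ and all sufficiently large $n$, there is an unweighted $n$-node network on which every randomized queueing protocol has competitive ratio at least $(\log n)^{11/10-\eta}$ against an adversary that observes the states of the nodes between requests.*

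A queueing request is a move operation of a distributed directory. In the mobile user problem of Awerbuch and Peleg [3], it can be implemented by finding the user and then moving the user to the requester. Both theorems therefore apply to directories, and to the larger of the find and move overheads of a tracking scheme. We do not determine the optimal exponents.

**Remark 1.1.** The cost in [10] is latency. In synchronous executions, latency equals communication for Arrow and for every other protocol that forwards a single message until it reaches the predecessor. For unrestricted protocols one has to count messages, because flooding serves sequential requests with optimal latency. In our model, the $O(\log n)$ upper bound for Arrow follows directly from [9].

**Organization of the Paper:** Section 2 defines the model and the network. Section 3 develops a geometric framework that does not refer to protocols. Section 4 applies it to deterministic protocols, and Section 5 applies it to randomized ones. Appendix A proves the standard analytic facts that we need.

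### 1.1 Related Work

Arrow is due to Raymond [20] and to Demmer and Herlihy [8]. Its concurrent executions were analyzed in [10, 12]. Awerbuch and Peleg [3] obtained deterministic polylogarithmic overheads on general networks from sparse covers. The directories in [5, 21] have ratio $O(\log^2 n\log\Delta)$ on networks of diameter $\Delta$. Better deterministic bounds are known for doubling metrics [13] and for rings [14].

The closest earlier result is the $\Omega(\log n/\log\log n)$ lower bound of Alon, Kalai, Ricklin, and Stockmeyer [2] for mobile user tracking. Corresponding bounds for distributed server problems, including queueing, appear in [4, 11]. The bound in [2] also holds for randomized protocols against oblivious adversaries, and no bound of that kind can exceed $O(\log n)$ for queueing.

Viewing a location service as a system of intersecting search sets and update sets goes back to Mullender and Vitányi [17] and to [3]. Topological arguments have been used to prove lower bounds for network decompositions [16] and recently for tree covers [6]; see [19] for nearly matching tree covers. Those bounds count clusters or trees. Counting is not enough here, because a single walk can visit many nearby meeting points cheaply. Our last step is a quantitative variant of the partition-of-unity proof of Lebesgue's covering theorem. We also use the random-projection hashing of [7], and we combine counting with concentration of measure in the manner of the blowing-up method [1].

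## 2 Model, Problem Statement, and Preliminaries

**Communication Model:** The network is a connected unweighted graph $G=(V,E)$ that is known to all nodes. A node acts only when it issues a request or receives a message. Memory, computation, and message size are unlimited. Sending a message over an edge costs $1$.

We only need executions in which messages are delivered in the order in which they were sent, and in which a request is issued only when no message is in transit. A *configuration* is the list of node states at such a time. A node is *touched* when it issues a request or receives a message.

**The Distributed Queueing Problem:** The tail of the queue starts at a node $v_0$, and requests are issued at $v_1,v_2,\dots$. We use only one requirement: if $v_i\ne v_{i-1}$, then the request at $v_i$ causes a message to be delivered to $v_{i-1}$. Let $\mathrm{opt}=\sum_i \mathrm{dist}_G(v_{i-1},v_i)$. A deterministic protocol is *$c$-competitive* if $\mathrm{cost}\le c\cdot\mathrm{opt}+b$ for all request sequences. The constant $b$ may depend on $G$ and on the protocol.

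A randomized protocol may draw its initial configuration from a discrete distribution and toss finitely many coins in each step. An *adaptive adversary* issues a bounded number of requests and sees the configuration before each of them. Competitiveness now means $\mathbb E[\mathrm{cost}]\le c\,\mathbb E[\mathrm{opt}]+b$ for all such adversaries.

**Parameters:** Fix $0<\varepsilon<1/200$ and let the dimension $d$ be large. Asymptotic notation refers to $d\to\infty$, with constants that depend only on $\varepsilon$. Put
$$K=\lceil d^\varepsilon\rceil,\qquad D=d^5,\qquad N=d^9,\qquad \theta=d^{-2},$$
$$\sigma_j=\frac{K^j}{10\sqrt d},\qquad \rho_j=\frac{\sigma_j d}{K^4},\qquad \tau_j=\sqrt{\sigma_j^2-\sigma_{j-1}^2}.$$
Let $L$ be the least index with $\rho_L\ge d^2$. Then $L=O(1)$, $\rho_L\le Kd^2$, and $K^L\le d^2$. We write $B(x,r)$ for a closed Euclidean ball in $\mathbb R^d$, and we set $X_j=B(0,D-1-jd)$.

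**The Network:** Given $n$, let $d$ be the largest integer with $(8d^5+1)^d\le n$. Thus $d=\Theta(\log n/\log\log n)$. By the usual packing bound, there is an $n$-point set $V\subseteq B(0,D)$ such that every point of $B(0,D)$ is within distance $1/4$ of $V$. Two nodes are adjacent if their Euclidean distance is at most $1$. For $y\in\mathbb R^d$, let $\hat y$ be a nearest node, with ties broken in a fixed order.

**Lemma 2.1.** *For all nodes $u,v$, we have $|u-v|\le\mathrm{dist}_G(u,v)\le2|u-v|+1$. A connected set of at most $s+1$ nodes can be covered by at most $1+2s/\rho$ balls of radius $\rho$.*

*Proof.* The lower bound is clear. For the upper bound, cut the segment $uv$ into pieces of length at most $1/2$ and round their endpoints to $V$. For the cover, traverse a spanning tree by a walk of at most $2s$ steps and take every $(\lfloor\rho\rfloor+1)$-th node as a center. ∎

**Gaussian Smoothing:** The letter $g$ always denotes a fresh standard Gaussian vector in $\mathbb R^d$. We have $\mathbb E|g|\le\sqrt d$ and $\Pr[|g|>10\sqrt d]\le e^{-d}$. Define $P_\sigma f(x)=\mathbb E f(x+\sigma g)$, so that $P_{\sigma_{j+1}}=P_{\tau_{j+1}}P_{\sigma_j}$. The next two lemmas are proved in Appendix A.

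**Lemma 2.2.** *Let $f:\mathbb R^d\to[0,1]$ be measurable.*

1. *$|\nabla P_\sigma f|\le (K\,P_\sigma f+e^{-K})/\sigma$.*
2. *$P_{\tau_{j+1}}\big[(P_{\sigma_j}f)^2\big]\le (P_{\sigma_{j+1}}f)^{1+1/(2K^2)}$.*
3. *Let $\beta>0$. If $P_{\sigma_j}f\le e^{-\beta/\sigma_j^2}$ on a set $Z$ with $\Pr[z+\tau_{j+1}g\in Z]\ge 1/2$, then $P_{\sigma_{j+1}}f(z)\le 2e^{-\beta/(4\sigma_{j+1}^2)}$.*

**Lemma 2.3.** *Let $\mathcal F$ be a convex set of continuous functions on a compact metric space $\Omega$. Suppose that for every probability measure $\nu$ on $\Omega$, some $f\in\mathcal F$ has $\int f\,d\nu>a$. Then some $f\in\mathcal F$ exceeds $a$ everywhere.*

## 3 Analysis of Smooth Random Sets

We start with an informal outline, in which powers of $K$ are ignored. In a protocol with ratio about $C$, a request near the tail should meet a previously touched node within $C$ messages. In Section 4, we sort the touched nodes into layers by age. The layer of age $\sigma\sqrt d$ depends on the current position only through Gaussian noise of deviation $\sigma$. It is covered by $w=C/\sqrt d$ balls of radius $\sigma d$.

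In Section 3.1, we merge nodes at distance up to $\sigma d$ into classes, one scale at a time, and discard classes that are rarely used. Section 3.2 shows that the intersections with the search sets survive up to $\sigma=d/C$. At that scale a search meets $r=(C/d)^2$ classes, so some class is hit with probability about $1/r$. Such classes can only occur near $wr$ places. Section 3.3 shows that their barycenters move slowly, and Section 3.4 deduces that $wr\ge d$. This gives $C\ge d^{7/6}$.

For the whole section, fix an index $1\le J<L$ with $\sigma_J\le d^{-1/6}$. We write $t\vee j=\max\{t,j\}$.

**Definition 3.1 (Layer).** A *layer of scale* $t\in\{0,\dots,L\}$ assigns measurably to each $z\in\mathbb R^d$ the distribution of a random set $W(z)\subseteq V\cap B(z,\rho_L)$ of at most $N$ nodes. It has *width* $w\ge1$ if $W(z)$ can always be covered by at most $w$ balls of radius $\rho_{t\vee J}$.

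### 3.1 Merging and Pruning

For each $1\le j\le J$, draw $K$ independent hash functions $h\mapsto\lfloor\langle g,h\rangle/\rho_j+\xi\rfloor$, where $\xi$ is uniform in $[0,1]$. Two nodes belong to the same *class* of the partition $\Pi_j$ if all functions of the levels $j,\dots,J$ agree on them. Let $\Pi_0$ be the partition into singletons. The partitions $\Pi=(\Pi_0,\dots,\Pi_J)$ are nested.

Write $Q_j(h)$ for the class of $h$ in $\Pi_j$, and $S^j$ for the union of the classes of $\Pi_j$ that meet a set $S$. For $s\ge d$, we call $S$ *$s$-regular* if $|S|\le s+1$ and $S$ meets at most $K^2s/\rho_j$ classes of $\Pi_j$ for each $1\le j\le J$.

**Lemma 3.1.** *Two nodes at distance more than $\rho_j$ share a class of $\Pi_j$ with probability at most $0.7^K$. A fixed connected set of at most $s+1$ nodes is $s$-regular with probability $1-O(1/K)$.*

*Proof.* A level-$j$ function can agree on two such nodes only if a standard normal variable has absolute value below $1$. This has probability less than $0.7$.

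A level-$j$ function separates two adjacent nodes with probability at most $1/\rho_j$. Hence $\Pi_j$ cuts at most $2Ks/\rho_j$ edges of a spanning tree of the set in expectation. The number of classes is at most one more than the number of cut edges. Since $s\ge\rho_j$, Markov's inequality gives the claim. ∎

We prune with the soft threshold $\chi(m)=m/(m+\theta)$. The function $\psi(m)=m\chi(m)$ satisfies
$$m-\theta\le\psi(m)\le\min\{m,m^2/\theta\},\qquad 0\le\psi'(m)\le2\chi(m).\tag{1}$$

Fix $\Pi$ and a layer of scale $t$. For a level $j\le J$ and a point $x$, consider the following experiment. Set $x_j=x$ and $x_{i-1}=x_i+\tau_i g$ for $i=j,\dots,1$. Then draw $W=W(x_0+\sigma_tg)$. This set is distributed as $W(x+\sigma_{t,j}g)$, where
$$\sigma_{t,j}^2=\sigma_t^2+\sigma_j^2-\sigma_0^2\ge\sigma_{t\vee j}^2 .$$
By induction on $j$, define the *survival weight* $u_j$, the *mass* $m^j$, and the *raw mass* $a^j$ of a node $h$ by
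$$u_j(h)=\prod_{i<j}\chi\big(m^i_{Q_i(h)}(x_i)\big),\qquad m^j_h(x)=\mathbb E\big[\mathbf 1_{h\in W}\,u_j(h)\big],\qquad a^j_h(x)=\Pr[h\in W].$$
Here $m_Q^j=\sum_{h\in Q}m_h^j$, and $a^j_Q$ is defined in the same way. The definitions and (1) give
$$m^{j+1}_h=P_{\tau_{j+1}}\big[\chi(m^j_{Q_j(h)})\,m^j_h\big],\qquad a^j_h-j\theta\le m^j_h\le a^j_h,\qquad \sum_h a^j_h\le N.\tag{2}$$
The *load* of a set $A\subseteq V$ is
$$\lambda_j(A,x)=\mathbb E\Big[\max_{h\in W\cap A}u_j(h)\Big],$$
where an empty maximum is $0$. The load is monotone and subadditive in $A$ and continuous in $x$. In the experiment for $j=J$, we also put $\pi_Q(x)=\Pr[W\cap Q\neq\emptyset]$.

**Definition 3.2 (Strong Class).** A class $Q\in\Pi_J$ is *$\delta$-strong at $x$* for the layer if $\pi_Q(x)\ge\delta$ and $m^J_Q(x)\ge\theta$.

In particular, $Q$ is $\delta$-strong at $x$ if $\lambda_J(Q,x)\ge\delta\ge\theta$.

### 3.2 Preserving Intersections

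Consider $O(1)$ layers and a measurable function $e:\mathbb R^d\to[0,1]$. (The function $e$ is needed only in Section 5.) The *total load* of a set $S$ is
$$\Lambda_j(S,x)=P_{\sigma_j}e(x)+\sum_{\text{layers}}\lambda_j(S^j,x).$$
Let $\alpha_j=4^{-j-1}$.

**Lemma 3.2.** *Fix $\Pi$, and let $s\ge d$ satisfy $s\sigma_J\le d/K^{10}$. For each $y\in\mathbb R^d$, let $S(y)$ be a random subset of $V$ whose distribution is measurable in $y$. Suppose that $\Lambda_0(S(y),x)\ge1/4$ almost surely whenever $x\in X_0$ and $|y-x|\le1$. Then for every $x\in X_J$, the set $S=S(x+\sigma_Jg)$ satisfies*
$$\Pr\big[S\text{ is }s\text{-regular and }\Lambda_J(S,x)<\alpha_J\big]=o(1).$$

*Proof.* Let $\mathcal S_j(x)$ be the family of $s$-regular sets $S$ with $\Lambda_j(S,x)<\alpha_j$, and let $\beta_j=8^{-j}/100$. We show by induction that
$$\Pr\big[S(x+\sigma_jg)\in\mathcal S_j(x)\big]\le e^{-\beta_j/\sigma_j^2}\qquad\text{for all }x\in X_j.\tag{3}$$
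For $j=0$, the event forces $|\sigma_0g|>1$, which has probability at most $e^{-d}=e^{-\beta_0/\sigma_0^2}$. For the step, fix $z\in X_{j+1}$ and write $\tau=\tau_{j+1}$.

We first show that few classes matter at $z$. Call $Q\in\Pi_{j+1}$ *heavy* if $a^{j+1}_Q(z)>e^{-2K^3}$ in some layer. There are fewer than $e^{3K^3}-1$ heavy classes. Let $H$ be their union. In each layer, $a^j_Q/N$ has the form $P_{\sigma_j}f$ with $0\le f\le1$, and then $a^{j+1}_Q/N=P_{\sigma_{j+1}}f$. By (1), (2), and part 2 of Lemma 2.2,
$$\sum_{h\notin H}m^{j+1}_h(z)\le\frac1\theta\sum_{Q\in\Pi_j,\ Q\cap H=\emptyset}P_\tau\big[(a^j_Q)^2\big](z)\le\frac{N^2e^{-K}}\theta=o(1).\tag{4}$$

Now group the sets $S\in\mathcal S_{j+1}(z)$ according to $T=S^{j+1}\cap H$. By regularity, the logarithm of the number of groups is at most
$$3K^3\cdot\frac{K^2s}{\rho_{j+1}}=\frac{3K^9s\sigma_{j+1}}{d\,\sigma_{j+1}^2}\le\frac{3}{K\sigma_{j+1}^2}.\tag{5}$$
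Fix a nonempty group $\mathcal S$ with its set $T$, and put $A=T\cup(V\setminus H)$. The weight $u_{j+1}$ depends only on $x_0,\dots,x_j$, so we can define
$$\Gamma(x)=P_{\sigma_j}e(x)+\sum_{\text{layers}}\mathbb E\Big[\max_{h\in W\cap A}u_{j+1}(h)\ \Big|\ x_j=x\Big].$$
Every $S\in\mathcal S$ satisfies $T\subseteq S^{j+1}$ and $S^j\subseteq A$. The first inclusion and (4) give
$$P_\tau\Gamma(z)\le\Lambda_{j+1}(S,z)+o(1)\le\alpha_j/4+o(1).$$
The point $z+\tau g$ lies in $X_j$ with probability $1-o(1)$. By Markov's inequality, it therefore lies in $Z=\{x\in X_j:\Gamma(x)<3\alpha_j/4\}$ with probability at least $1/2$.

By (1), replacing $u_j$ with $u_{j+1}$ loses at most $\theta$ of the mass of each class of $\Pi_j$. We have $s\le d^{3/2}$, so the second inclusion gives
$$\Lambda_j(S,x)\le\Gamma(x)+O(s\theta)<\alpha_j\qquad\text{for all }S\in\mathcal S\text{ and }x\in Z.$$
Thus $\mathcal S\subseteq\mathcal S_j(x)$ for all $x\in Z$. By (3), part 3 of Lemma 2.2 applies to $f(y)=\Pr[S(y)\in\mathcal S]$ and yields
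$$\Pr[S(z+\sigma_{j+1}g)\in\mathcal S]\le2e^{-\beta_j/(4\sigma_{j+1}^2)}.$$
Summing over the groups and using (5) proves (3) for $j+1$. ∎

### 3.3 Bounding the Motion of Barycenters

We now let $\Pi$ be random and fix a layer of scale $t$. For $Q\in\Pi_j$, we drop the level from the notation and write
$$\chi_Q=\chi(m_Q),\qquad \psi_Q=\psi(m_Q),\qquad b_Q=\frac1{m_Q}\sum_{h\in Q}m_h\,h .$$
Each mass is a Gaussian smoothing of a bounded nonnegative function. It is therefore smooth with bounded gradient, and it is either positive everywhere or identically zero. We omit classes of mass zero. We denote the Jacobian matrix of $b_Q$ by $b'_Q$, and the nuclear norm (the sum of the singular values) by $\|\cdot\|_1$.

A quantity is *negligible* if it is at most $e^{-\Omega(K)}$. For functions indexed by the classes of $\Pi_j$, we write $Y_Q\preceq Y_Q^*$ if
$$\sup_{x\in\mathbb R^d}\ \mathbb E_\Pi\sum_{Q\in\Pi_j}\big(Y_Q(x)-Y_Q^*(x)\big)_+\quad\text{is negligible.}$$
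This relation is transitive. It is preserved by multiplying both sides by a factor in $[0,d^{O(1)}]$, by summing over the subclasses of a class, and by Gaussian smoothing.

**Lemma 3.3.** *For $0\le j\le J$ and $Q\in\Pi_j$, the following hold.*

1. *$|\nabla\psi_Q|\preceq O(K/\sigma_{t\vee j})\,\psi_Q$.*
2. *$\chi_Q\sum_{h\in Q}a_h\,(|h-b_Q|-\rho_j)_+\preceq0$.*
3. *$\psi_Q\|b_Q'\|_1\preceq O(d/K^2)\,\psi_Q$.*

*Proof.* For $j\ge1$, let $A$ range over the classes of $\Pi_{j-1}$ inside $Q$. By (2),
$$m_Q=P_{\tau_j}\sum_A\psi_A,\qquad m_Qb_Q=P_{\tau_j}\sum_A\psi_Ab_A.\tag{6}$$

For claim 1, we use $|\nabla\psi_Q|\le2\chi_Q|\nabla m_Q|$. If $j=0$ or $j\ge t$, then $m_Q$ is a smoothing of a $[0,N]$-valued function with deviation at least $\sigma_{t\vee j}/2$. Part 1 of Lemma 2.2 gives the claim, and the total error is negligible because $\sum_Q\chi_Q\le N/\theta$. If $1\le j<t$, then (6) and induction give $|\nabla m_Q|\preceq O(K/\sigma_t)m_Q$, which also suffices.

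For claim 2, note that for $h\in Q$,
$$|h-b_Q|\le\rho_j+\frac{2D}{m_Q}\sum_{h'\in Q,\ |h-h'|>\rho_j}a_{h'}.$$
We have $\chi_Q/m_Q\le1/\theta$, and raw masses do not depend on $\Pi$. By Lemma 3.1, the expected sum over $Q$ in claim 2 is at most $2DN^2\cdot0.7^K/\theta$.

Claim 3 is trivial for $j=0$, where $b_Q$ is constant. For $j\ge1$, differentiating (6) at $z$ gives
$$m_Q(z)\,b_Q'(z)=\mathbb E\sum_A\Big[\psi_A(x)\,b_A'(x)+\big(b_A(x)-b_Q(z)\big)\nabla\psi_A(x)^{\mathsf T}\Big],\qquad x=z+\tau_jg.$$
By the triangle inequality and (2),
$$\mathbb E\sum_A\psi_A(x)\,|b_A(x)-b_Q(z)|\le\sum_{h\in Q}m_h(z)\,|h-b_Q(z)|.$$
Since $\|uv^{\mathsf T}\|_1=|u||v|$, claims 1 and 3 for level $j-1$ imply
$$m_Q\|b_Q'\|_1\preceq O(d/K^2)\,m_Q+O(K/\sigma_{j-1})\sum_{h\in Q}m_h|h-b_Q|.$$
Multiply both sides by $\chi_Q$. Claim 2 gives $\chi_Q\sum_{h\in Q}m_h|h-b_Q|\preceq\rho_j\psi_Q$, and we have $K\rho_j/\sigma_{j-1}=d/K^2$. ∎

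### 3.4 Finding a Point Without Strong Classes

**Theorem 3.4.** *Consider $O(1)$ layers. Let layer $i$ have width $w_i$, and let $0<\delta_i\le1$ satisfy $w_i/\delta_i\le d/K^2$. Then there is a point $z\in X_J$ such that, with probability at least $1/2$ over $\Pi$, no layer $i$ has a $\delta_i$-strong class at $z$.*

*Proof.* Assume the contrary. Let $t_i$ be the scale of layer $i$, and let $k=\lceil20/\varepsilon\rceil$. For each layer $i$ and each $Q\in\Pi_J$, use the quantities of that layer to define the weight $\varphi_{i,Q}=(\pi_Q/\delta_i)^k\psi_Q$ and the barycenter $b_{i,Q}$. Put
$$\Phi=\mathbb E_\Pi\sum_{i,Q}\varphi_{i,Q},\qquad F=\frac1\Phi\,\mathbb E_\Pi\sum_{i,Q}\varphi_{i,Q}\,b_{i,Q}.$$
The expectations are finite sums. A strong class has weight at least $\theta/2$, so $\Phi\ge\theta/4$ on $X_J$, and $F$ is smooth there. Note also that $(\pi_Q/\delta_i)^k\le d^{O(1)}$.

*The map is close to the identity.* The set $W(z+\sigma_{t_i,J}g)$ lies in $B(z,2\rho_L)$ unless $|g|>10\sqrt d$. Hence the nodes outside this ball have negligible total mass at $z$. It follows that
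$$|F(z)-z|\le2\rho_L+1\le d^3\qquad\text{for all }z\in X_J.\tag{7}$$

*Most of the weight is near few points.* Fix $z\in X_J$. Call a point $p$ *popular* for layer $i$ if $W(z+\sigma_{t_i,J}g)$ meets $B(p,2\rho_J)$ with probability at least $\delta_i/(2K)$. This notion does not depend on $\Pi$. Choose a maximal set $M_i$ of popular points with pairwise distances greater than $6\rho_{t_i\vee J}$. A ball of radius $\rho_{t_i\vee J}$ meets at most one of the balls $B(p,2\rho_J)$ with $p\in M_i$. Therefore
$$|M_i|\le2Kw_i/\delta_i\le2d/K.$$

We claim that the pairs $(i,Q)$ with an unpopular barycenter contribute only $O(d^{-9})\Phi(z)$ to $\Phi(z)$. The pairs with $\pi_Q<\delta_i/K$ contribute $O(NK^{-k})=O(d^{-11})$. For every other such pair, the nodes of $Q$ outside $B(b_{i,Q},2\rho_J)$ have raw mass at least $\delta_i/(2K)$. By claim 2 of Lemma 3.3, the expected sum of $\chi_Q$ over these pairs is negligible. Since $\varphi_{i,Q}\le d^{O(1)}\chi_Q$, the claim follows.

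*The Jacobian is small.* We have
$$\Phi F'=\mathbb E_\Pi\sum_{i,Q}\Big[\varphi_{i,Q}\,b'_{i,Q}+(b_{i,Q}-F)\nabla\varphi_{i,Q}^{\mathsf T}\Big].\tag{8}$$
Lemma 3.3 and part 1 of Lemma 2.2, applied to $\pi_Q$, give
$$\varphi_{i,Q}\|b'_{i,Q}\|_1\preceq O(d/K^2)\,\varphi_{i,Q},\qquad|\nabla\varphi_{i,Q}|\preceq O(K/\sigma_{t_i\vee J})\,\varphi_{i,Q}.$$
In particular, $\|F'(z)\|_1=O(d+DK/\sigma_0)\le d^6$.

Let $\mathsf P$ be the orthogonal projection whose kernel is spanned by $F(z)$ and the points of all the sets $M_i$. The kernel has dimension $q=O(d/K)$. A popular barycenter satisfies $|\mathsf Pb_{i,Q}|\le6\rho_{t_i\vee J}$, and every barycenter has norm at most $D$. So (8) gives
$$\|\mathsf PF'(z)\|_1\le O(d/K^2)+O(d/K^3)+O(d^{-9}DK/\sigma_0)=O(d/K^2).$$
The matrices $F'(z)$ and $\mathsf PF'(z)$ differ by a matrix of rank at most $q$. By Weyl's inequality, the $d-q$ smallest singular values of $F'(z)$ sum to $O(d/K^2)$. The inequality of arithmetic and geometric means now gives
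$$|\det F'(z)|\le d^{6q}\,K^{-(d-q)}<1/2.\tag{9}$$

Let $D'\ge D/2$ be the radius of $X_J$, and let $p\in B(0,D'-d^3)$. By (7), the map $z\mapsto p+z-F(z)$ sends $X_J$ into itself. By Brouwer's theorem it has a fixed point, so $p\in F(X_J)$. Thus the volume of $F(X_J)$ is at least $(1-2d^{-2})^d>1/2$ times that of $X_J$. But this volume is at most $\int_{X_J}|\det F'|$, which contradicts (9). ∎

## 4 Analysis of Deterministic Protocols

Let $c=\lfloor d^{7/6}/(48K^{13})\rfloor$ and $C=48c$, so that $C\geq d$. Let $J$ be the largest index with $\sigma_J\le d^{-1/6}$. We assume that a deterministic protocol is $c$-competitive on $G$ and derive a contradiction.

### 4.1 Search Sets and Visits

The integer $\mathrm{cost}-c\cdot\mathrm{opt}$ is bounded above, so some request sequence maximizes it. Let $\mathcal C$ be the configuration after this sequence. Every continuation from $\mathcal C$ satisfies $\mathrm{cost}\le c\cdot\mathrm{opt}$. From now on, all executions start in $\mathcal C$, and $U$ denotes the set of nodes touched since then.

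The *search set* $R(v)$ consists of $v$ and the receivers of the first $C$ messages caused by a request at $v$ in configuration $\mathcal C$. If there are fewer messages, we take all receivers. This set is connected and has at most $C+1$ nodes.

**Lemma 4.1.** *After any nonempty request sequence, a request at a node $v$ with $R(v)\cap U=\emptyset$ costs at least $C$.*

*Proof.* The nodes of $R(v)$ are still in their states from $\mathcal C$. By induction, the first $C$ messages are the same as they would be in $\mathcal C$. If the execution ended with fewer than $C$ messages, it would stay inside $R(v)$. It would then miss the current tail, which lies in $U$. ∎

To *visit* a node $a$, the adversary first issues a request at $a$. Then, as long as there is a node $v$ with $\mathrm{dist}_G(a,v)\le6$ and $R(v)\cap U=\emptyset$, it issues a request at the first such node. The visit ends because $v\in R(v)$. Afterwards,
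$$R(v)\cap U\ne\emptyset\qquad\text{whenever }\mathrm{dist}_G(a,v)\le6.\tag{10}$$

**Lemma 4.2.** *Let $a_0$ be the tail in $\mathcal C$. Visiting $a_1,\dots,a_m$ costs at most $2c\sum_i\mathrm{dist}_G(a_{i-1},a_i)$. If a block of consecutive visits costs $s$, then the nodes touched during the block form a connected set of size at most $s+1$.*

*Proof.* Let $\ell$ be the sum of the distances, and let $q$ be the number of additional requests. Then $\mathrm{opt}\le\ell+12q$. Lemma 4.1 gives $48cq\le\mathrm{cost}\le c\ell+12cq$, which implies the first claim. The nodes touched by one request are connected by edges that carried messages, and they include the previous requester. This implies the second claim. ∎

### 4.2 Constructing the Layers

**Lemma 4.3.** *There are layers $W_0,\dots,W_L$ of scales $0,\dots,L$ and width $w=O(CK^6/\sqrt d)$ such that, for all $x\in X_0$ and $v\in V\cap B(x,5/4)$,*
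$$\sum_{t=0}^L\Pr\big[W_t(x+\sigma_tg)\cap R(v)\neq\emptyset\big]>\frac12.\tag{11}$$

*Proof.* The left side is continuous on the compact set of admissible pairs $(x,v)$. It is affine under mixing layers, and mixing preserves the width. By Lemma 2.3, it suffices to obtain (11) on average for a given distribution of $(x,v)$. Let $\mu$ be the marginal distribution of $x$.

*The request sequence.* Consider the Markov chain with $x\sim\mu$, $z_0=x+\sigma_0g$, and $z_t=z_{t-1}+\tau_tg$. Take an ordered tree of height $L$ whose root has $D$ children and whose other inner nodes have $K$ children. It has $m=DK^{L-1}$ leaves.

Label the root with a sample of $z_L$. Given the label of a node at height $t$, label its children with independent samples from the conditional distribution of $z_{t-1}$ given $z_t$. In the same way, attach to each leaf a sample of $x$ given $z_0$. The labels on each root-to-leaf path then have the distribution of the chain. The adversary visits the nodes $\hat z_0$ of the leaves from left to right.

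*Its cost.* Consider two consecutive leaves whose lowest common ancestor has height $t$. Their labels are at expected distance at most $2\sigma_t\sqrt d$. Since $|\hat z_0-z_0|\le|z_0-x|+1/4$, the two visited nodes are at expected graph distance $O(K^t)$. There are at most $m/K^{t-1}$ such pairs, and reaching the first leaf takes distance $O(D)$. By Lemma 4.2, the expected total cost is $O(CKm)$, which is $o(N)$.

*The layers.* Choose a leaf uniformly at random, and let $x,z_0,\dots,z_L$ be the labels on its path. Let block $0$ be its own visit. For $t\ge1$, let block $t$ consist of the visits to the earlier leaves whose lowest common ancestor with it has height $t$. Each block is consecutive. Let $U_t$ be the set of nodes touched during block $t$. At the end of the leaf's visit, $U=U_0\cup\dots\cup U_L$.

For $t<L$, block $t$ lies within a uniformly random subtree with $K^t$ leaves. Its expected cost is therefore $O(CK^{t+1})$. Call this block *cheap* if it costs at most $CK^{t+2}$, and call block $L$ cheap if it costs less than $N$. All blocks are cheap with probability $1-o(1)$.

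Put $U_t'=U_t\cap B(z_t,\rho_L)$ if block $t$ is cheap, and $U'_t=\emptyset$ otherwise. Let $W_t(z)$ have the conditional distribution of $U_t'$ given $z_t=z$. The layer $W_L$ has width $1$. By Lemmas 2.1 and 4.2, the other layers have width
$$1+2CK^{t+2}/\rho_t=1+20CK^6/\sqrt d.$$

Given $z_t$ and the position of the leaf, $U_t'$ is independent of $x$. For $t=0$, this holds by the way $x$ was sampled. For $t\ge1$, it holds because block $t$ ends before any leaf below the ancestor of height $t-1$ is visited. The distribution of $(x,z_t)$ does not depend on the position of the leaf. Hence, given $x$, the set $U_t'$ is distributed as $W_t(x+\sigma_tg)$.

*The intersections.* With probability $1-o(1)$, all blocks are cheap, $|z_0-x|\le1$, and $|z_t-x|\le\rho_L/2$ for all $t$. In this event, let $v\in V\cap B(x,5/4)$. Then $|v-\hat z_0|\le5/2$, so $\mathrm{dist}_G(v,\hat z_0)\le6$. By (10), $R(v)$ meets some $U_t$. Since $R(v)\subseteq B(x,C+2)\subseteq B(z_t,\rho_L)$, it also meets $U_t'$. The average of the left side of (11) is thus at least $1-o(1)$. ∎

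### 4.3 Bounding the Competitive Ratio

**Proof of Theorem 1.1.** Apply Lemma 3.2 to the layers of Lemma 4.3, with $S(y)=R(\hat y)$, $e=0$, and $s=C$. We have $s\sigma_J\le d/K^{13}$, and the hypothesis on $\Lambda_0$ follows from (11).

Fix $z\in X_J$. By Lemma 3.1, with probability $1-o(1)$ the partitions $\Pi$ are such that $S(z+\sigma_Jg)$ is $C$-regular with probability at least $1/2$. For each such $\Pi$, Lemma 3.2 provides a $C$-regular set $S$ with $\Lambda_J(S,z)\ge\alpha_J$. By subadditivity, some layer has a class $Q\in\Pi_J$ with
$$\lambda_J(Q,z)\ge\delta:=\frac{\alpha_J\rho_J}{(L+1)K^2C}=\Omega\Big(\frac{d^{5/6}}{K^7C}\Big).$$
As $\delta\ge\theta$, this class is $\delta$-strong at $z$. On the other hand,
$$w/\delta=O\big(K^{13}C^2/d^{4/3}\big)=O(d/K^{13}).$$
This contradicts Theorem 3.4. Hence no deterministic protocol is $c$-competitive. Since $d=\Theta(\log n/\log\log n)$, choosing $\varepsilon<\eta/13$ completes the proof. ∎

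## 5 Queueing Cost Against an Adaptive Adversary

The search sets of a randomized protocol are random, and the adversary cannot choose a request after seeing its search. We therefore exchange the roles in Lemma 3.2. The search sets form a layer, and $S(y)$ is the set touched by one visit.

Let $c=\lfloor d^{11/10}/(48K^{13})\rfloor$ and $C=48c$. Let $J$ be the largest index with $\sigma_J\le d^{-3/10}$, and put $s=CK^{J+2}$. Then $s\ge C\ge d$ and
$$s\sigma_J\le d/K^{10},\qquad s/\rho_J=10CK^6/\sqrt d,\qquad\rho_J\ge d^{7/10}/K^5.\tag{12}$$
Assume that a randomized protocol is $c$-competitive against adaptive adversaries.

### 5.1 Basic Properties of Randomized Executions

There is a configuration $\mathcal C$ from which every adversary has $\mathbb E[\mathrm{cost}-c\cdot\mathrm{opt}]\le1$. To see this, take an adversary that comes within less than $1/2$ of the supremum of this expectation from the start. Suppose that each of its final configurations allowed a continuation of value more than $1$. Continuing on a finite set of them with total probability at least $1/2$ would then exceed the supremum.

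Define $R(v)$ from $\mathcal C$ as before. It is now a random set. If we use the same coins in both executions, the proof of Lemma 4.1 shows that a request at $v$ costs at least $C$ with probability at least $\Pr[R(v)\cap U=\emptyset]$. Here $U$ is regarded as fixed.

A visit to $a$ now continues as long as this probability is at least $1/2$ for some $v$ with $\mathrm{dist}_G(a,v)\le6$. In the notation of Lemma 4.2, we get
$$24c\,\mathbb E[q]\le\mathbb E[\mathrm{cost}]\le c\ell+12c\,\mathbb E[q]+1.$$
Thus $\mathbb E[\mathrm{cost}]\le2c\ell+2$. The second claim of that lemma is unchanged.

Define the *search layer* $W^*(z)=R(\hat z)\cap B(z,\rho_L)$. It has scale $0$ and width $1+2C/\rho_J$. Let $\lambda^*$ denote its load, and put $\delta^*=\alpha_J\rho_J/(2K^2s)$. Call $x\in X_J$ *bad* if, with probability at least $1/2$ over $\Pi$, all classes $Q\in\Pi_J$ have $\lambda^*_J(Q,x)\le\delta^*$. The bad points form a compact set, because loads are continuous and $\Pi$ takes finitely many values.

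### 5.2 Covering the Bad Points

**Lemma 5.1.** *There are layers $W_{J+1},\dots,W_L$ of scales $J+1,\dots,L$ and width $O(CK^6/\sqrt d)$ such that every bad point $x$ satisfies*
$$\sum_{t>J}\Pr\big[W_t(x+\sigma_{t,J}g)\cap R(\hat y')\ne\emptyset\big]>\alpha_J/7,\tag{13}$$
*where $y'=x+\sigma_Jg$ and $R(\hat y')$ are drawn independently of the layers.*

*Proof.* By Lemma 2.3, it suffices to obtain (13) on average for a distribution $\mu$ on the bad points. We repeat the tree construction of Lemma 4.3 with heights $J,\dots,L$ and with the chain
$$z_J=x\sim\mu,\qquad z_{J+1}=x+\sigma_{J+1,J}\,g,\qquad z_t=z_{t-1}+\tau_tg\quad(t>J+1).$$
At a leaf with label $x$, the adversary draws a fresh point $y=x+\sigma_Jg$ and visits $\hat y$.

There are now $m=DK^{L-1-J}$ leaves. At most $m/K^{t-1-J}$ consecutive pairs have their lowest common ancestor at height $t$, and each such pair contributes expected distance $O(K^t)$. The expected total cost is therefore $O(CK^{J+1}m)=o(N)$.

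For a uniformly random leaf, let block $J$ be its own visit, and define the blocks $t>J$ as before. For $J\le t<L$, block $t$ again has expected cost $O(CK^{t+1})$. For $t>J$, define $U_t$, $U_t'$, and $W_t$ exactly as in Lemma 4.3. These layers have the stated width, and given $x$, the set $U_t'$ is distributed as $W_t(x+\sigma_{t,J}g)$.

Condition on the position of the leaf, on $x$, and on the execution before the leaf's visit. This fixes $U^-=\bigcup_{t>J}U_t$, while $y$ is still distributed as $x+\sigma_Jg$. Let $S(y)$ be the set touched by a visit to $\hat y$ at this moment, and let $e(z)=\Pr[R(\hat z)\cap U^-\ne\emptyset]$.

We apply Lemma 3.2 to the search layer alone. To check its hypothesis, let $p\in X_0$ and $y,z\in B(p,1)$. Then $\mathrm{dist}_G(\hat y,\hat z)\le6$. By the stopping rule of a visit, $W^*(z)=R(\hat z)$ meets $S(y)\cup U^-$ with probability more than $1/2$, for every outcome of $S(y)$. Averaging over $z=p+\sigma_0g$ gives $\Lambda_0(S(y),p)\ge1/4$.

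Now remove the conditioning and draw $\Pi$ independently. With probability $1-o(1)$, the set $S=S(y)$ is connected and has at most $s+1$ nodes. By Lemmas 3.1 and 3.2, with probability $1-o(1)$ it is $s$-regular and
$$P_{\sigma_J}e(x)+\lambda^*_J(S^J,x)\ge\alpha_J.$$
Since $x$ is bad, with probability at least $1/2$ every $s$-regular set has $\lambda^*_J(S^J,x)\le\alpha_J/2$. Therefore
$$\Pr[R(\hat y')\cap U^-\ne\emptyset]=\mathbb E\big[P_{\sigma_J}e(x)\big]\ge\alpha_J/5.$$
With probability $1-o(1)$, all blocks are cheap and $R(\hat y')\subseteq B(z_t,\rho_L)$ for all $t$. Replacing each $U_t$ with $U_t'$ thus loses only $o(1)$, and (13) holds on average. ∎

**Proof of Theorem 1.2.** Consider the search layer together with the layers of Lemma 5.1, and let $x\in X_J$. If $x$ is not bad, then with probability more than $1/2$ the search layer has a $\delta^*$-strong class at $x$, because $\delta^*\ge\theta$.

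Suppose that $x$ is bad. By (13), there are an index $t>J$ and a fixed connected set $R$ of at most $C+1$ nodes such that $W_t(x+\sigma_{t,J}g)$ meets $R$ with probability $\Omega(1)$. Discard the nodes $h\in R$ with $a^J_h(x)<(J+1)\theta$ in this layer. This lowers the probability by $O(C\theta)=o(1)$. By (2), every remaining node has $m^J_h(x)\ge\theta$.

With probability $1-o(1)$, the original set $R$ is $C$-regular. In that case the remaining nodes lie in at most $K^2C/\rho_J$ classes of $\Pi_J$. One of these classes is $\delta$-strong at $x$, for a value $\delta=\Omega(\rho_J/(K^2C))$ that does not depend on $x$.

By (12), in every layer the ratio of the width to the threshold is
$$O\big(K^{13}C^2/d^{6/5}\big)=O(d/K^{13}).$$
This contradicts Theorem 3.4. Choosing $\varepsilon<\eta/13$ completes the proof. ∎

## A Gaussian Smoothing and Minimax

We use two classical facts about the standard Gaussian measure.

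- *Concentration* [15]. If a set has measure at least $1/2$, then the points at distance at least $r$ from it have measure at most $e^{-r^2/2}$.
- *Hypercontractivity* [18]. For $0\le\kappa\le1$, the operator $T_\kappa f(x)=\mathbb Ef(\kappa x+\sqrt{1-\kappa^2}\,g)$ satisfies $\|T_\kappa f\|_2\le\|f\|_{1+\kappa^2}$.

**Proof of Lemma 2.2.** The derivative of $P_\sigma f$ at $x$ in a unit direction $u$ is $\mathbb E[f(x+\sigma g)\langle g,u\rangle]/\sigma$. The event $\langle g,u\rangle\le K$ contributes at most $KP_\sigma f(x)/\sigma$. Its complement contributes at most $e^{-K^2/2}/\sigma$. This proves part 1.

For part 2, fix $z$ and apply hypercontractivity to $\tilde f(x)=f(z+\sigma_{j+1}x)$ with $\kappa^2=1-K^{-2}$. The left side equals $\|T_\kappa\tilde f\|_2^2$. Since $0\le\tilde f\le1$, it is at most $(\mathbb E\tilde f)^{2/(2-K^{-2})}$. The exponent is at least $1+1/(2K^2)$.

For part 3, the Cauchy–Schwarz inequality, applied to the ratio of two Gaussian densities, gives
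$$P_\sigma f(x+v)\le\sqrt{P_\sigma f(x)}\;e^{|v|^2/(2\sigma^2)}.$$
Hence $P_{\sigma_j}f\le e^{-\beta/(4\sigma_j^2)}$ at all points at distance less than $\sqrt{\beta/2}$ from $Z$. By concentration, $z+\tau_{j+1}g$ fails to be such a point with probability at most $e^{-\beta/(4\tau_{j+1}^2)}$. Both $\sigma_j$ and $\tau_{j+1}$ are at most $\sigma_{j+1}$, so adding the two bounds proves the claim. ∎

**Proof of Lemma 2.3.** Otherwise $\mathcal F$ is disjoint from the open convex set $\mathcal O$ of continuous functions that exceed $a$ everywhere. By the Hahn–Banach and Riesz theorems, there is a nonzero signed measure $\nu$ with $\int f\,d\nu\le\int f^*\,d\nu$ for all $f\in\mathcal F$ and $f^*\in\mathcal O$. Since its integrals are bounded below on $\mathcal O$, the measure $\nu$ is positive, and we may normalize it to a probability measure. Letting $f^*$ decrease to the constant $a$ gives $\int f\,d\nu\le a$ for all $f\in\mathcal F$, a contradiction. ∎
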